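\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\ep}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Volumes of instanton moduli spaces of large charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z_d$ be the equivariant volume of the Uhlenbeck space of framed $G$-bundles of charge $d$ on the plane. For every simple group $G$ and all positive rotation parameters, we determine the asymptotics of $Z_d$ as $d\to\infty$, up to a positive constant independent of $d$ and of the Coulomb parameter. We also obtain the strong coupling asymptotics of the Nekrasov partition function. The proof uses a modular resolution of the Uhlenbeck space to reduce the problem to the non-stationary periodic Toda equation.
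\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple, simply connected complex group, with Lie algebra $\mathfrak g$ and Cartan subalgebra $\ft$. Framed $G$-bundles of charge $d$ on the plane, or equivalently framed instantons on $S^4$, form a smooth variety. Adding ideal instantons produces the \emph{Uhlenbeck space} $\cU^d$, a singular affine cone. Its equivariant volume
\[
Z_d(a;\ep_1,\ep_2)=\int_{\cU^d}1
\]
is a rational function of the Coulomb parameter $a\in\ft$ and of the weights $\ep_1,\ep_2$ of the plane. The series $Z(a;q)=\sum_dZ_dq^d$ is the instanton partition function of Nekrasov \cite{Ne}. Its behaviour for small $\ep_1,\ep_2$, order by order in $q$, is described by Seiberg--Witten theory \cite{NO,NY,BE}.

For $SL_N$ one computes $Z_d$ on the smooth moduli space of framed torsion-free sheaves. This leads to upper bounds on $Z_d$ and to convergence theorems \cite{ILT,FM,ABT,LF}. For the other classical groups there are contour integrals \cite{NS,Ma,Ch}, but the sheaf-theoretic resolution is lost. Indeed, Scalise \cite{Sc} constructed a moduli space of framed symplectic sheaves, proper and birational over the Uhlenbeck space, and showed that it is singular in general. For exceptional groups no ADHM description is known.

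We study the volumes for all $G$ at once, in the regime of large charge. To write the answer, let $\gamma_1,\dots,\gamma_r$ be the simple coroots and put $\gamma_0=-\theta^\vee$, where $\theta$ is the highest root. Normalize the invariant form by $(\gamma_0,\gamma_0)=2$. Let $n_i$ be the integers with $n_0=1$ and $\sum n_i\gamma_i=0$, and set
\begin{equation}\label{eq:const}
h=\sum_{i=0}^rn_i,\qquad l_i=\frac{(\gamma_i,\gamma_i)}2,\qquad
D=\prod_{i=0}^r\Big(\frac{n_i}{l_i}\Big)^{n_i},\qquad
\mu=\tr\Big(\sum_{i=0}^rn_i\,\gamma_i\otimes\gamma_i\Big)^{1/2}.
\end{equation}
Thus $h$ is the dual Coxeter number, and $\mu$, the trace of the positive square root, is the sum of the masses of the affine Toda system. For $\ep_1,\ep_2>0$ put
\begin{equation}\label{eq:const2}
\delta=\frac{\ep_1^2+3\ep_1\ep_2+\ep_2^2}{12\,\ep_1\ep_2}\dim\mathfrak g,\qquad
\mathsf B=\mu(\ep_1+\ep_2)\sqrt{\frac h{\ep_1\ep_2}},\qquad
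q_d=D\Big(\frac{\ep_1\ep_2d}h\Big)^h,
\end{equation}
and let $P(a)=\prod_\alpha\Gamma_2(\ep_1+\ep_2+\alpha(a)\,|\,\ep_1,\ep_2)$, a product of Barnes double gamma functions over all the roots. Our main result, Thm.~\ref{thm:main}, says that away from the poles of $P$
\begin{equation}\label{eq:main}
Z_d(a)=\mathsf C\;P(a)\;q_d^{\frac{(a,a)}{2\ep_1\ep_2}-d}\;d^{\frac{\delta-1}2}\;e^{hd-\mathsf B\sqrt d}\,\big(1+O(d^{-1/8})\big),
\end{equation}
where $\mathsf C>0$ depends only on $G,\ep_1,\ep_2$. We do not evaluate $\mathsf C$. The asymptotics of $Z(a;q)$ for $q\to+\infty$ is given in Thm.~\ref{thm:strong}.

Strong coupling expansions of this shape are expected near the point of the Coulomb branch where all monopoles are massless. For $SL_N$ they have been studied through Seiberg--Witten theory, isomonodromy and matrix models \cite{DS,ILT,BGT}. For $SL_2$ and general $\ep_1,\ep_2$, a formal expansion is proposed in \cite{GMS}. We have not found \eqref{eq:main} in the literature. The number $D$ is the one which appears in the gluino condensate computed from monopoles in \cite{DHK}; here it is extracted from the instanton moduli spaces themselves. The factor $P(a)$ is the inverse of the perturbative part of the partition function, which is therefore determined by the instanton part. As $Z$ is the $J$-function of the thick affine Grassmannian \cite{Br}, this is an infinite-dimensional analogue of Gamma conjecture I \cite{GGI,Cw}.

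The material is arranged in five further sections. Section 2 sets the notation and quotes two facts on Whittaker functions. Section 3 resolves $\cU^d$ by a smooth Deligne--Mumford moduli stack and deduces a recursion for the volumes. The use of stable maps there follows \cite{Br,BrF}, and the link between instantons and the periodic Toda equation is due to Braverman \cite{Br}, who treats bundles with a Borel structure on a line. Sections 4 and 5 study this equation at large time, first on a compact torus and then at spatial infinity. Section 6 identifies the value at infinity with $Z$ and proves the two theorems.

\section{Preliminaries and notation}

\subsection{Root data}

We write $T$, $W$, $\mathsf R$ and $Q^\vee$ for the maximal torus, the Weyl group, the root system and the coroot lattice. For $b\in\ft$ we put $b^2=(b,b)$, using the complex bilinear form, while $|b|$ is the Hermitian norm. The letters $c,C$ denote positive constants which may change from line to line. The function
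\[
V(y)=\sum_{i=0}^rn_ie^{(\gamma_i,y)}
\]
is strictly convex on $\ft_{\mathbb R}$ and has its minimum $h$ at $0$. Let $\Omega$ be the positive square root of its Hessian at $0$, so that $\mu=\tr\Omega$.

For $j\in\{0,\dots,r\}$, the $\gamma_i$ with $i\ne j$ are the simple coroots of a subsystem $\mathsf R_j\subseteq\mathsf R$ of rank $r$. We call $W_j$ its Weyl group and $\rho_j$ the half-sum of its positive roots. Thus $(\rho_j,\gamma_i)=1$ for $i\neq j$, and $(\rho_j,\gamma_j)=1-h/n_j<0$. We write
\[
2\rho_j=\sum_{i\ne j}m_i\gamma_i;\qquad\text{then}\quad m_i>0,\quad\sum_{i\ne j}m_i=2\rho_j^2 .
\]

By definition $\log\Gamma_2(w|\ep_1,\ep_2)$ is the derivative at $s=0$ of $\zeta_2(s,w)=\sum_{m,n\ge0}(w+m\ep_1+n\ep_2)^{-s}$. The function $\Gamma_2$ has no zeros, and
\begin{equation}\label{eq:barnes}
\Gamma_2(w+\kappa|1,\kappa)=\frac{\sqrt{2\pi}}{\Gamma(w)}\Gamma_2(w|1,\kappa),\qquad
\Gamma_2(cw|c\ep_1,c\ep_2)=c^{-\zeta_2(0,w)}\Gamma_2(w|\ep_1,\ep_2).
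\end{equation}
Here $\zeta_2(0,w)$ is a quadratic polynomial with leading term $w^2/2\ep_1\ep_2$.

\subsection{Uhlenbeck spaces and their volumes}

Let $X_1,X_2$ be projective lines with coordinates $x_1,x_2$. Let $\Bun^d$ be the moduli space of $G$-bundles of charge $d$ on $X_1\times X_2$, trivialized on the two lines at infinity. We use the following facts from \cite{BFG}.
\begin{itemize}
\item $\Bun^d$ is smooth and connected, of dimension $2hd$.
\item It is the space of maps of degree $d$ from $X_2$ to the thick Grassmannian $\mathbf{Gr}=G((x_1^{-1}))/G[x_1]$ which send $\infty$ to the base point.
\item Its general point has $d$ distinct jumping lines $x_1=\mathrm{const}$.
\end{itemize}

Choose an embedding $G\subseteq SL_N$, of Dynkin index $\iota$. It induces an injection of $\Bun^d$ into the affine ADHM variety of rank $N$ and charge $\iota d$, and we let $\cU^d$ be the closure of the image. This variety has the same normalization as the Uhlenbeck space of \cite{BFG}, hence the same volume. Its points consist of a framed $G$-bundle and a zero-cycle on $\mathbb A^2$.

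The torus $T\times\mathbb C^*\times\mathbb C^*$, with equivariant parameters $(a,\ep_1,\ep_2)$, has a single fixed point on $\cU^d$. The volume $Z_d$ is the equivariant multiplicity at that point. It is homogeneous of degree $-2hd$, invariant under $W$ and symmetric in $\ep_1,\ep_2$. For $\ep_1,\ep_2>0$ we have $Z_d(0)>0$, and we call $a$ \emph{admissible} if $\alpha(a)+m\ep_1+n\ep_2\ne0$ for all $\alpha\in\mathsf R$ and $m,n\ge1$. These are the points where $P$ is finite.

\begin{lem}\label{lem:reg}
$Z_d$ is regular at every admissible point.
\end{lem}
\begin{proof}
By the localization theorem, it suffices to show that the vector field $(a,\ep_1,\ep_2)$ vanishes only at the vertex of $\cU^d$. At a zero of the field, the cycle is supported at the origin. The based map to $\mathbf{Gr}$ has an expansion $\exp\sum_{m,n\ge1}J_{mn}x_1^{-m}x_2^{-n}$ with $J_{mn}\in\mathfrak g$. The components of $J_{mn}$ have the nonzero weights $\alpha(a)+m\ep_1+n\ep_2$, where $\alpha\in\mathsf R\cup\{0\}$. So they vanish, and the bundle is trivial.
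\end{proof}

The fixed points of $T\times\mathbb C^*$ on $\mathbf{Gr}$ are labelled $t^\lambda$, with $\lambda\in Q^\vee$. We choose the sign so that translation by $t^\lambda$ replaces $a$ with $a+\ep_1\lambda$. The ample generator $\mathcal L$ of the Picard group, linearized trivially at the base point, satisfies
\[
c_1(\mathcal L)|_{t^\lambda}=-(a,\lambda)-\ep_1\lambda^2/2 .
\]
For an effective divisor $\Xi\subset\mathbb A^1$, let $\Gr_\Xi\subset\mathbf{Gr}$ classify $G$-bundles on $X_1$ trivialized away from $\Xi$. These are the fibres of the ind-projective Beilinson--Drinfeld family over the symmetric powers of $\mathbb A^1$.

\subsection{Whittaker functions}\label{sub:whit}

Fix $j$. For $x\in\ft$ and $i\ne j$ put $z_i=l_ie^{(\gamma_i,x)}$. For generic $b\in\ft$ there is a unique solution of
\[
\Big(\tfrac12\Delta-\sum_{i\ne j}z_i\Big)\varphi_b=\tfrac12b^2\varphi_b
\]
of the form
\[
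\varphi_b(x)=\frac{e^{(b,x)}}{\Gamma^{(j)}(b)}\,(1+\cdots),\qquad
\Gamma^{(j)}(b)=\prod_{\alpha\in\mathsf R_j^+}\Gamma(1+\alpha(b)),
\]
where the dots stand for a power series in the $z_i$ without constant term. The first fact we need is the integrability of the open Toda lattice.

\begin{lem}[Kostant; see \cite{GW}]\label{lem:kostant}
For each homogeneous $W_j$-invariant polynomial $f$ on $\ft$ there is a differential operator $D_f$ with $D_f\varphi_b=f(b)\varphi_b$. It is a polynomial of weighted degree at most $\deg f$ in the partial derivatives, of weight $1$, and the $z_i$, of weight $2$.
\end{lem}

The second fact is a Pieri formula. For a nonzero coweight $\lambda$ of $\mathsf R_j$ set
\[
e_\lambda(b)=\prod_{\alpha\in\mathsf R_j,\ \alpha(\lambda)>0}\ \prod_{k=0}^{\alpha(\lambda)-1}\frac1{-\alpha(b)-k}.
\]

\begin{lem}[van Diejen--Emsiz]\label{lem:pieri}
Let $\omega\ne0$ be an antidominant coweight of $\mathsf R_j$. If $\omega$ is minuscule, put $\Sigma=W_j\omega$. If $\omega$ is a short coroot of a simple factor of $\mathsf R_j$, put $\Sigma=W_j\omega\cup\{0\}$ and $e_0=-\sum_{\lambda\in W_j\omega}e_\lambda$. In both cases
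\[
e^{(\omega,x)}\varphi_b(x)=\sum_{\lambda\in\Sigma}e_\lambda(b)\,\varphi_{b+\lambda}(x).
\]
\end{lem}

This is \cite[Thm.~3]{DE}, applied to each simple factor after a reflection and a translation of $x$. It is stated there for the class-one Whittaker function. By \cite{Ha,BO}, that function is a constant multiple of $\sum_w\varphi_{wb}/\prod_{\alpha>0}\sin\pi\alpha(wb)$. For generic $b$ the exponents of the summands lie in distinct cosets of the coweight lattice, so the identity separates into identities for the $\varphi_{wb}$.

In the second case the coefficients have a geometric meaning. The Schubert variety $Y_\omega$ in the affine Grassmannian of the simple factor has dimension $-(2\rho_j,\omega)$, and its fixed points are indexed by $\Sigma$. For $\ep_1=1$, its equivariant multiplicity at $t^\lambda$ is $e_\lambda$. Indeed, for $\lambda\ne0$ the denominators in $e_\lambda$ are the tangent weights, and the sum of all the multiplicities is $\int_{Y_\omega}1=0$.

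\section{A modular resolution of the Uhlenbeck space}

\subsection{Framed bundles on nodal surfaces}

\begin{defn}
A \emph{weak framed bundle} of charge $d\ge1$ consists of a prestable curve $C$ of genus zero with marked points $p_0,p_\infty$, and a $G$-bundle $E$ of total charge $d$ on $X_1\times C$, trivialized on $\{\infty\}\times C$. We require $E$ to be trivial on $X_1\times\{p_\infty\}$, and each component of $C$ carrying charge zero to have at least three special points. We write $\cM_d$ for the stack of these objects, and $\widetilde\cU^d$ for the total space of the line bundle $T_{p_\infty}C$ on $\cM_d$.
\end{defn}

If $C$ is smooth, a nonzero tangent vector at $p_\infty$ identifies $(C,p_0,p_\infty)$ with $(X_2,0,\infty)$. Hence $\Bun^d$ is an open substack of $\widetilde\cU^d$. The second factor $\mathbb C^*$ acts by scaling the fibres, with weight $\ep_2$.

\begin{prop}\label{prop:stack}
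$\cM_d$ is a smooth irreducible Deligne--Mumford stack, proper over $\mathrm{Sym}^{\iota d}\mathbb A^1$. The singular curves form a normal crossing divisor in it.
\end{prop}
\begin{proof}
Take a family over $S$. Let $\mathcal E$ be the associated vector bundle of rank $N$, and let $\mathrm{pr}$ be the projection to $X_1\times S$. The complex $R\mathrm{pr}_*\mathcal E(-p_\infty)$ is acyclic along $\{\infty\}\times S$. Its determinant cuts out a relative divisor $\Xi\subset\mathbb A^1\times S$, of degree $\iota d$ by Riemann--Roch.

Away from $\Xi$, the bundle $\mathcal E$ is trivial on the fibres of $\mathrm{pr}$. To see this, note that a nontrivial bundle of degree zero on an end component not containing $p_\infty$ has a nonzero section vanishing at the node. So $\mathcal E$ is trivial on such components, and we contract them and use induction. Since $SL_N/G$ is affine, $E$ is trivial on the same fibres. The trivialization along $X_1\times\{p_\infty\}$ therefore extends uniquely to the complement of $\Xi$. We get a stable map $C\to\Gr_\Xi$ sending $p_\infty$ to the base point.

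By Cramer's rule, the equation of $\Xi$ annihilates $R^1\mathrm{pr}_*\mathcal E(-p_\infty)$. The trivialization thus has poles bounded by $\Xi$, and the map lands in a fixed projective subfamily of the Beilinson--Drinfeld family. Conversely, a based stable map to $\Gr_\Xi$ defines a weak framed bundle, and it is a closed condition that $\Xi$ be its divisor. So $\cM_d$ is a closed substack of a relative stack of stable maps. It is therefore Deligne--Mumford and proper over the symmetric power.

The obstructions to deforming the framed bundle along with $C$ lie in
\[
H^2\big(X_1\times C,\operatorname{ad}E(-\{\infty\}\times C)\big)=H^1\big(X_1,(R^1\mathrm{pr}_*\operatorname{ad}E)(-1)\big).
\]
This group vanishes because $R^1\mathrm{pr}_*\operatorname{ad}E$ is torsion. Hence $\cM_d$ is smooth over the stack of prestable curves. It follows that $\cM_d$ is smooth, that its boundary has normal crossings, and that the irreducible substack $[\Bun^d/\mathbb C^*]$ is dense.
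\end{proof}

\begin{prop}\label{prop:res}
The map $\Bun^d\to\cU^d$ extends to a proper birational equivariant morphism $\widetilde\cU^d\to\cU^d$.
\end{prop}
\begin{proof}
Let $R$ be a discrete valuation ring, and consider a point of $\Bun^d$ over its fraction field. The stack $\widetilde\cU^d$ is smooth and separated, and $\cU^d$ is affine. It is therefore enough to show that, up to extensions of $R$, the point has a limit in $\widetilde\cU^d$ if and only if it has one in $\cU^d$.

Whenever a limit $C/R$ exists in $\cM_d$, we contract the components of the special fibre which do not contain $p_\infty$. We obtain $\mathbb P^1_R$, with a coordinate $x'$ that vanishes at $p_0$ and has its pole at $p_\infty$. Then $x_2=tx'$ for an element $t$ of the fraction field, and the limit exists in $\widetilde\cU^d$ exactly when $t\in R$.

Suppose this is so. Scaling $x_2$ extends to an action of the monoid $\mathbb A^1$ on $\cU^d$, so we may assume $t=1$. The bundle descends to $X_1\times\mathbb P^1_R$ away from finitely many lines $x'=\mathrm{const}\neq\infty$ of the special fibre. The trivialization off $\Xi$ extends it across these lines, except at finitely many points of the affine plane. The reflexive extension of $\mathcal E$ is a flat family of framed torsion-free sheaves, and it gives a limit in the ADHM variety.

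Conversely, suppose there is a limit in $\cU^d$. The moduli space of framed sheaves is proper over the ADHM variety, so $\mathcal E$ extends to a flat family of framed torsion-free sheaves. Then $\Xi$ extends to a divisor in $\mathbb A^1_R$ which is finite over $R$, and there is a limit in $\cM_d$. The family of sheaves is locally free over a neighbourhood of $x_2=\infty$. On this neighbourhood the map to $\Gr_\Xi$ extends, because the Grassmannian of $G$ is closed in that of $SL_N$.

If $t\notin R$, the part of the special fibre of $C$ lying over $x'\ne0$ goes to $x_2=\infty$, hence to the base point. By stability it carries no rational tails. The component of $p_\infty$ then has charge zero and only two special points, a contradiction.
\end{proof}

\subsection{A recursion for the volumes}

By homogeneity we assume from now on that $\ep_1=1$ and $\ep_2=\kappa$, except in the statements of the final theorems.

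\begin{prop}\label{prop:rec}
Let $e_\lambda$ be as in Lemma \ref{lem:pieri}, for $j=0$ and $\omega=\gamma_0$, and put $e_\lambda=0$ for $\lambda\notin\Sigma$. Define $S_d(\lambda)$ by $S_0(\lambda)=\delta_{\lambda,0}$ and
\begin{equation}\label{eq:rec}
\big(d\kappa+(a,\lambda)+\tfrac12\lambda^2\big)S_d(\lambda)=\sum_{\lambda'}S_{d-1}(\lambda')\,e_{\lambda-\lambda'}(a+\lambda').
\end{equation}
Then $Z_d=\sum_\lambda S_d(\lambda)$.
\end{prop}
\begin{proof}
Regard $\cM_d$ as a stack of stable maps to $\mathbf{Gr}$. Let $\mathrm{ev}$ be the evaluation at $p_0$, and let $\psi$ be the cotangent class at $p_\infty$. Prop.~\ref{prop:res} gives $Z_d=\int_{\cM_d}(\kappa-\psi)^{-1}$. Let $S_d(\lambda)$ be the contribution to this integral of the fixed components on which $\mathrm{ev}=t^\lambda$. Let $K_d(\lambda;a)$ be their contribution to $\int_{\cM_d}1$. We prove that these $S_d$ satisfy \eqref{eq:rec}.

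Let $\mathcal D_k$ be the boundary divisor where a node separates the marked points and the side of $p_0$ has degree $k$. We have the relation of Lee and Pandharipande \cite{LP},
\[
\mathrm{ev}^*c_1(\mathcal L)=d\psi-\sum_{k=1}^{d-1}k\,[\mathcal D_k].
\]
Indeed, up to a pullback from $\cM_d$, the class of $\mathcal L$ on the universal curve is $d[p_\infty]$ minus the divisors swept out by the tails not containing $p_\infty$, each weighted by its degree. Restricting to the two sections gives the relation.

Since $\mathbf{Gr}$ is homogeneous, the normalization of $\mathcal D_k$ is a fibre bundle over $\cM_{d-k}$. Over a fixed component $F$ with $\mathrm{ev}=t^{\lambda'}$, it is the product of $F$ and the translate of $\cM_k$ by $t^{\lambda'}$. We integrate $(d\kappa-\mathrm{ev}^*c_1(\mathcal L))/(\kappa-\psi)$ and obtain
\[
\big(d\kappa+(a,\lambda)+\tfrac12\lambda^2\big)S_d(\lambda)=\sum_{k=1}^dk\sum_{\lambda'}S_{d-k}(\lambda')K_k(\lambda-\lambda';a+\lambda').
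\]

The $K_k$ are the localizations of the pushforward of $[\cM_k]$ by the proper map $(\Xi,\mathrm{ev})$ to the Beilinson--Drinfeld family. At a general point of $\cM_k$, the space $\Gr_\Xi$ is a product of $k$ affine Grassmannians. Rescaling $x_2$ independently in the factors changes neither $\Xi$ nor $\mathrm{ev}$. So for $k\ge2$ the fibres have positive dimension, and $K_k=0$.

For $k=1$, consider the maps $\exp\big(n/(x_1-c_1)(x_2-c_2)\big)$ with $n$ in the minimal nilpotent orbit. This orbit has dimension $2h-2$, so these maps are dense in $\Bun^1$. In $\cM_1$ we may generically take $c_2=-1$. The value at $x_2=0$ then determines $(c_1,n)$, and it lies in a copy of $Y_{\gamma_0}$, which has dimension $2h-2$. Thus $\cM_1$ maps birationally onto $\mathbb A^1\times Y_{\gamma_0}$, and $K_1(\lambda;a)=e_\lambda(a)$.
\end{proof}

\section{The periodic Toda equation}

Let $\kappa>0$, $\nu=\kappa/2h$ and $\La=e^{\nu t}$. We study the equation
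\begin{equation}\label{eq:toda}
\partial_t\Phi=-\tfrac12\Delta\Phi+\La^2V(y)\Phi .
\end{equation}

\subsection*{Strategy of the proof}

The recursion \eqref{eq:rec} has the same coefficients as the Pieri formula. This will let us write a power series solution of \eqref{eq:toda} as a sum of Whittaker functions, whose coefficients add up to $Z$. All Whittaker functions have the same growth along a certain ray, so $Z$ is a limit of the solution along that ray. For imaginary $y$, equation \eqref{eq:toda} is a heat equation whose solutions concentrate at $y=0$ as $t\to\infty$. We treat this first, and in Section 5 we carry the result from $y=0$ to the end of the ray.

\subsection{Series solutions}

A \emph{solution of exponent} $p\in\ft$ is a series $\Phi=\sum_{\beta\in Q^\vee}f_\beta(t)e^{(p+\beta,y)}$, entire in $y$, which satisfies \eqref{eq:toda}. Equivalently,
\begin{equation}\label{eq:coef}
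\dot f_\beta=-\tfrac12(p+\beta)^2f_\beta+\La^2\sum_in_if_{\beta-\gamma_i}.
\end{equation}
We put $\|\Phi(t)\|^2=\sum|f_\beta(t)|^2$. The forward Cauchy problem for \eqref{eq:coef} is well posed in $\ell^2$ and in every exponentially weighted $\ell^1$ space. For real $p$ the flow preserves positivity. Hence a nonnegative family which satisfies \eqref{eq:coef} with $\le$ in place of equality is bounded by the solution with the same initial value. We refer to this as \emph{domination}.

For $k\in\mathbb N^{r+1}$ put $|k|=\sum k_i$, $\beta_k=\sum k_i\gamma_i$ and
\[
\omega_p(k)=2\nu|k|+(p,\beta_k)+\tfrac12\beta_k^2 .
\]
Call $p$ \emph{non-resonant} if $\omega_p(k)\ne0$ for all $k\ne0$. Since $\Re\omega_p(k)\ge2\nu|k|-|p|^2/2$, this excludes a locally finite union of hyperplanes. For such $p$ define $\psi_0=1$ and $\omega_p(k)\psi_k=\sum_i\psi_{k-\mathbf 1_i}$, where the $\mathbf 1_i$ are the basis vectors and $\psi$ vanishes outside $\mathbb N^{r+1}$. The same inequality shows that $\Psi_p(z)=\sum\psi_kz^k$ is entire in $z_0,\dots,z_r$. We obtain the solution
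\begin{equation}\label{eq:Phip}
\Phi_p(y,t)=\La^{-p^2/2\nu}e^{(p,y)}\Psi_p(z),\qquad z_i=n_i\La^2e^{(\gamma_i,y)}.
\end{equation}

\subsection{The amplitude}

\begin{prop}\label{prop:bulk}
There is a real number $E_2$, depending only on $G$, with the following property. Put
\[
g(\La)=\La^{r/4+E_2/\nu}\exp\frac{h\La^2-\mu\La}{2\nu}.
\]
For non-resonant $p$ there is $A(p)\in\mathbb C$ such that, for $\eta$ in a fixed small ball of $\ft_{\mathbb R}$,
\[
\Phi_p(i\eta,t)=g(\La)\big(A(p)e^{-\La(\eta,\Omega\eta)/2}+\varepsilon_t(\eta)\big),\qquad
\|\varepsilon_t\|_{L^2}=O(\La^{-r/4-1/2}).
\]
Moreover $\|\Phi_p(t)\|=O(\La^{-r/4}g(\La))$. These estimates are locally uniform in $(p,\nu)$. The function $A$ is holomorphic in $p$ and continuous in $(p,\nu)$, and $A(0)\ne0$.
\end{prop}
\begin{proof}
For $y=i\eta$ the equation reads $\dot\Phi=L\Phi$, with $L=\frac12\Delta_\eta+\La^2V(i\eta)$. It acts on functions $e^{i(p,\eta)}f$, where $f$ is a function on the compact torus dual to $Q^\vee$, and $\|\cdot\|$ is the $L^2$ norm of $f$. On this torus, $\Re V(i\eta)$ attains its maximum $h$ only at $\eta=0$.

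In the variable $\xi=\La^{1/2}\eta$ we have
\[
L=h\La^2+\La L_0+\La^{1/2}L_1+L_2+O(\La^{-1/2}|\xi|^5),
\]
where
\[
L_0=\tfrac12\Delta-\tfrac12(\xi,\Omega^2\xi),\qquad
L_1=-\tfrac i6\sum n_k(\gamma_k,\xi)^3,\qquad L_2=\tfrac1{24}\sum n_k(\gamma_k,\xi)^4 .
\]
The top eigenvalue of $L_0$ is $-\mu/2$, with eigenfunction $e^{-(\xi,\Omega\xi)/2}$. We apply two steps of perturbation theory. The first correction to the eigenvalue vanishes by parity, and the second is a real number $E_2$. Multiplying by a cutoff, we get a function $u$ supported near $\eta=0$ such that
\[
\int u^2=1,\qquad\|\dot u\|=O(1),\qquad\|(L-E)u\|=O(\La^{-1/2}),\qquad E=h\La^2-\tfrac12\mu\La+E_2 .
\]
It differs from the normalized Gaussian by $O(\La^{-1/2})$ in $L^2$.

We claim that, for large $\La$,
\begin{equation}\label{eq:gap}
\int uw=0\quad\Longrightarrow\quad\Re\langle Lw,w\rangle\le(E-c\La)\|w\|^2 .
\end{equation}
Write $w=e^{i(p,\eta)}f$. Then
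\[
\Re\langle Lw,w\rangle\le-\tfrac12(1-\La^{-1/2})\|\nabla f\|^2+\La^2\int\Re V(i\eta)|f|^2+C\La^{1/2}\|f\|^2 .
\]
The first two terms are the form of a self-adjoint Schr\"odinger operator with one nondegenerate well. By the harmonic approximation \cite{Si}, its second eigenvalue is at most $E-2c\La$, and its top eigenfunction is the normalized Gaussian up to $o(1)$ in $L^2$. The component of $f$ along this eigenfunction is therefore $o(\|f\|)$. This proves \eqref{eq:gap}.

For any $L^2$ solution write $e^{-\int E\,dt}\Phi=\chi u+w$, with $\chi\in\mathbb C$ and $\int uw=0$. The operator $L$ is symmetric for the bilinear pairing, and $\int u\dot u=0$. Together with \eqref{eq:gap}, this gives
\[
|\dot\chi|\le C\|w\|+C\La^{-1/2}|\chi|,\qquad
\tfrac d{dt}\|w\|\le-c\La\|w\|+C(|\chi|+\|w\|).
\]
For large $\La$, the quantity $X=|\chi|+\La^{-1/2}\|w\|$ satisfies $\dot X\le C\La^{-1/2}X$. As $\La^{-1/2}$ is integrable in $t$, the function $\chi$ is bounded. The two inequalities then give $\|w\|=O(\La^{-1})$ and $\chi=\chi_\infty+O(\La^{-1/2})$. This proves the estimates, with $A(p)$ a fixed multiple of $\chi_\infty$. The regularity of $A$ follows from locally uniform convergence.

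Finally take $p=0$. The solution with $\chi=1$ and $w=0$ at a large time $t_1$ has $\chi_\infty=1+O(e^{-\nu t_1/2})\ne0$. Since $\chi_\infty$ is a bounded linear functional of the value at $t_1$, it is nonzero for some initial value $e^{(\beta,y)}$. All the coefficients of $\Phi_0$ are positive, so a multiple of $\Phi_0$ dominates this last solution. Hence $e^{-\int E\,dt}\|\Phi_0\|$ does not tend to zero, and $A(0)\ne0$.
\end{proof}

The Feynman--Kac formula and the $L^2$ bound for the heat kernel of the torus give pointwise bounds. For any solution, $\La\ge1$ and $0<\tau\le1/\La$,
\begin{equation}\label{eq:smooth}
|\Phi(i\eta,t+\tau)|\le C\tau^{-r/4}e^{C\La^2\tau+C|\eta|}\|\Phi(t)\|\qquad(\eta\in\ft_{\mathbb R}).
\end{equation}

\section{Behaviour of solutions at infinity}

In this section $j$ is fixed. We write $\rho=\rho_j$, $\varpi=|\mathsf R_j^+|/2$ and $\bar s=\min(s,1)$.

\subsection{A classical trajectory}

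Define $y^*(s)=-2\rho\log s+\mathrm{const}$ by the conditions $n_ie^{(\gamma_i,y^*(s))}=m_i/s^2$ for $i\ne j$. Put $K_0=\sum_{i\ne j}m_i\gamma_i\otimes\gamma_i$. This is the operator $\operatorname{ad}f\operatorname{ad}e$ on the Cartan subalgebra, for a principal $\mathfrak{sl}_2$-triple in the Lie algebra with simple roots $\gamma_i$, $i\ne j$. By Kostant's decomposition, its eigenvalues are the numbers $k(k+1)$, where $k$ runs over the exponents of $\mathsf R_j$. These exponents are at least $1$, and their sum is $2\varpi$.

\begin{lem}\label{lem:traj}
There is a real solution of $y''=\nabla V(y)$ on $(0,\infty)$ with the following properties.
\begin{enumerate}
\item $y$ and $y'$ decay exponentially at $\infty$. At $0$, the difference $\zeta=y-y^*$ satisfies $\zeta=O(s^{3/2})$ and $\zeta'=O(s^{1/2})$.
\item There is a real number $M_j$ such that, as $s_0\to0$,
\[
\int_{s_0}^\infty\big(\tfrac12|y'|^2+V(y)-h\big)ds=\frac{4\rho^2}{s_0}+M_j+o(1).
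\]
\item Let $K(s)$ be the Hessian of $V$ at $y(s)$. Then $c\bar s^{-2}\le K\le C\bar s^{-2}$. The equation $\Pi'=\Pi^2-K$ has a positive definite symmetric solution with $\Pi=\Omega+O(e^{-cs})$ at $\infty$ and $\tr\Pi=2\varpi/s+O(s^{-1/4})$ at $0$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a smooth path $y^0$ equal to $y^*$ on $(0,1]$ and to $0$ on $[2,\infty)$. The function $f=\nabla V(y^0)-(y^0)''$ is bounded and vanishes for $s\ge2$. On paths with $\zeta(0)=0$ and $\zeta'\in L^2$, the functional
\[
\int_0^\infty\Big(\tfrac12|\zeta'|^2+V(y^0+\zeta)-V(y^0)-(\nabla V(y^0),\zeta)+(f,\zeta)\Big)ds
\]
is convex, coercive and lower semicontinuous. Its minimizer gives a solution $y=y^0+\zeta$. The finiteness of the functional forces $y\to0$ at $\infty$, and $(y,\nabla V(y))\ge c|y|^2$ makes the decay exponential.

Near $0$ we have $\zeta''=s^{-2}(K_0+o(1))\zeta+O(1)$. Since $K_0\ge2$, it follows that $|\zeta|''\ge s^{-2}|\zeta|-C$. The maximum principle, with a multiple of $s^{3/2}$ as barrier, gives $\zeta=O(s^{3/2})$. Then $\zeta''=O(s^{-1/2})$, and (1) follows. The integrand in (2) is $4\rho^2/s^2+O(s^{-1/2})$ at $0$, which proves (2).

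By (1), as quadratic forms, $K=(1+O(s^{3/2}))K_0/s^2$ at $0$ and $K=(1+O(e^{-cs}))\Omega^2$ at $\infty$. Define
\[
(v,\Pi(s)v)=\min_{\xi(s)=v}\int_s^\infty\big(|\xi'|^2+(\xi,K\xi)\big).
\]
This solves the Riccati equation and is monotone in $K$, which gives the estimate at $\infty$. At $0$, we bound the minimum from both sides by the problems on $[s,\sqrt s]$ with a free and with a zero right end. The equation $\xi''=k(k+1)\xi/s^2$ has solutions $s^{-k}$ and $s^{k+1}$. Hence the eigenvalues of $s\Pi(s)$ are the exponents $k$, up to $O(s^{3/4})$.
\end{proof}

\subsection{Propagation along the trajectory}

Put $\mathcal N(s_0)=s_0^{\varpi+4\nu\rho^2}e^{4\rho^2\La/s_0}$, where $\La=e^{\nu t}$ is large.

\begin{prop}\label{prop:layer}
The following estimates hold locally uniformly in $p$.
\begin{enumerate}
\item For every solution of exponent $p$ on $[t-3/\La,t]$ and every $s_0\in(0,\frac12]$,
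\[
|\Phi(y(s_0),t-s_0/\La)|\le e^{C\La}\,\mathcal N(s_0)\,\|\Phi(t-3/\La)\| .
\]
\item There is $C_j>0$, independent of $p$ and $\La$, such that for non-resonant $p$
\[
\limsup_{s_0\to0}\left|\frac{\Phi_p(y(s_0),t-s_0/\La)}{\mathcal N(s_0)\,g(\La)\,e^{M_j\La}}-C_jA(p)\right|=O(\La^{-1/4}).
\]
\end{enumerate}
\end{prop}
\begin{proof}
We prove (2) first. Let $S=(\log\La)^2$. Cut off $y$ on $[S-1,S]$ so that $y(S)=y'(S)=0$, leaving $K$ and $\Pi$ unchanged. The errors caused by the cutoff are smaller than any power of $\La$.

\emph{Step 1: a Feynman--Kac formula.} Let $B$ be a standard Brownian motion in $\ft_{\mathbb R}$ with $B_{s_0}=0$. Apply It\^o's formula to $\Phi(y(s)+i\La^{-1/2}B_s,t-s/\La)$, multiplied by
\[
\exp\Big(\La\int_{s_0}^s\big(\tfrac12|y'|^2+e^{-2\nu s'/\La}V(y+i\La^{-1/2}B)\big)ds'+i\La^{1/2}\int_{s_0}^s(y',dB)\Big).
\]
By \eqref{eq:toda} the drift vanishes. The product is a martingale, since $\Phi$ and $\nabla\Phi$ grow at most exponentially in imaginary directions. Integrating the stochastic integral by parts, we find
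\begin{equation}\label{eq:FK}
\Phi(y(s_0),t-s_0/\La)=e^{\mathcal A}\;\mathbb E\big[e^{\mathcal Y}\,\Phi(i\La^{-1/2}B_S,t-S/\La)\big],
\end{equation}
where
\begin{align*}
\mathcal A&=\La\int_{s_0}^S\big(\tfrac12|y'|^2+e^{-2\nu s/\La}V(y)\big)ds,\\
\mathcal Y&=\int_{s_0}^S\Big(\La e^{-2\nu s/\La}\big(V(y+i\La^{-1/2}B)-V(y)\big)-i\La^{1/2}(y'',B)\Big)ds .
\end{align*}
The real part of the integrand of $\mathcal Y$ is never positive, because $V$ is a sum of exponentials with positive coefficients.

Let $\La_-=\La e^{-\nu S/\La}$. We use Lemma \ref{lem:traj}(2), together with $V(y)=2\rho^2/s^2+O(s^{-1/2})$ at $0$, and expand $e^{-2\nu s/\La}$ against $V(y)-h$. As $s_0\to0$, this gives
\begin{equation}\label{eq:action}
\mathcal A=\frac{4\rho^2\La}{s_0}+4\nu\rho^2\log s_0+M_j\La+\frac{h(\La^2-\La_-^2)}{2\nu}+\mathrm{const}+O(\La^{-1})+o(1).
\end{equation}

\emph{Step 2: the Gaussian weight.} Put
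\[
H_s=\exp\Big(-\tfrac12\int_{s_0}^s(B,KB)\Big),\qquad\mathcal G(s)=\exp\Big(-\tfrac12\int_{s_0}^s\tr\Pi\Big).
\]
The Riccati equation and It\^o's formula give
\begin{equation}\label{eq:gauss}
\mathbb E\big[H_se^{-(B_s,\Pi(s)B_s)/2}\big]=\mathcal G(s).
\end{equation}
Under the probability measure with density proportional to $H_s$, the vector $B_s$ is centred Gaussian with covariance at most $s$. As $\Pi\le C/\bar s$, we deduce that $\mathbb E H_s\le CS^{r/2}\mathcal G(s)$ for $s\le S$.

Let $\tau$ be the first time at which $|B_s|$ reaches $\varrho(s)=\La^{1/20}\bar s^{2/5}$. Before $\tau$, since $y''=\nabla V(y)$, the integrand of $\mathcal Y$ equals
\[
-\tfrac12(B,KB)+O\big(\La^{-1/2}\bar s^{-2}(|B|^3+s|B|)\big).
\]
The integral of the error is $O(\La^{-1/4})$, uniformly in $s_0$. Therefore
\begin{equation}\label{eq:tube}
e^{\mathcal Y}=H_S(1+O(\La^{-1/4}))\ \text{ if }\tau>S,\qquad|e^{\mathcal Y}|\le CH_\tau\ \text{ if }\tau\le S .
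\end{equation}

\emph{Step 3: paths with $\tau\le S$.} Put $s_{k+1}=s_k+\bar s_k$. If $\tau\in[s_{k+1},s_{k+2}]$, then either $B$ oscillates by at least $\varrho(s_k)/2$ on $[s_k,s_{k+2}]$, or $|B|\ge\varrho(s_k)/2$ throughout $[s_k,s_{k+1}]$. If $\tau\le s_1$, the first alternative holds with $k=0$.

Given the path up to time $s_k$, the first alternative has probability at most $Ce^{-c\varrho(s_k)^2/\bar s_k}$. In the second, $H_\tau/H_{s_k}$ satisfies the same bound, because $K\ge c\bar s^{-2}$. Also $\mathcal G(s_k)\le\bar s_k^{-C}e^{CS}\mathcal G(S)$. Thus, for every $n$ and uniformly in $s_0$,
\begin{equation}\label{eq:exit}
\mathbb E[H_\tau;\tau\le S]\le e^{CS}\mathcal G(S)\sum_{s_k\le S}\bar s_k^{-C}\exp\big(-c\La^{1/10}\bar s_k^{-1/5}\big)=O(\La^{-n})\,\mathcal G(S).
\end{equation}
By Prop.~\ref{prop:bulk} and \eqref{eq:smooth}, used with time step $\La^{-2}$, the last factor in \eqref{eq:FK} is at most $\La^Cg(\La_-)\exp(C\La^{-1/2}|B_S|)$. The exponential has bounded conditional expectation at time $\tau$. So these paths contribute $O(\La^{-1})g(\La_-)\mathcal G(S)$ to the expectation in \eqref{eq:FK}.

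\emph{Step 4: the main term.} For $\tau>S$ we insert Prop.~\ref{prop:bulk}. Its error term, as a function of $B_S$, has $L^2$ norm $O(\La^{-1/2})$. We condition at time $S-1$ and apply the Cauchy--Schwarz inequality to the heat kernel. The contribution of the error is then at most $C\La^{-1/2}g(\La_-)\mathbb EH_{S-1}$. In the Gaussian term we may replace $(\La_-/\La)\Omega$ by $\Pi(S)$. By \eqref{eq:gauss}, \eqref{eq:tube} and \eqref{eq:exit}, the expectation in \eqref{eq:FK} equals
\[
g(\La_-)\,\mathcal G(S)\,\big(A(p)+O(\La^{-1/4})\big).
\]
By Lemma \ref{lem:traj}(3), as $s_0\to0$ the quantity $s_0^{-\varpi}\mathcal G(S)$ tends to a positive constant times $e^{-\mu S/2}(1+O(e^{-cS}))$. Moreover
\[
g(\La_-)e^{h(\La^2-\La_-^2)/2\nu}=g(\La)e^{\mu S/2}\big(1+O(S^2/\La)\big).
\]
Together with \eqref{eq:action}, this proves (2).

For (1), use \eqref{eq:FK} with $S=2$. Then $\mathcal A\le4\rho^2\La/s_0+4\nu\rho^2\log s_0+C\La$ and $|e^{\mathcal Y}|\le CH_{\min(\tau,1)}$. By Steps 2 and 3, the expectation of the latter is $O(s_0^\varpi)$. It remains to apply \eqref{eq:smooth} with time step $1/\La$.
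\end{proof}

\section{Asymptotics of the volumes}

\subsection{The partition function as a limit}

Assume $l_j=1$, so that $\gamma_j$ is a short coroot of $\mathsf R$. If it is a coroot of $\mathsf R_j$, it is short there too. Otherwise it is minuscule for $\mathsf R_j$. In either case Lemma \ref{lem:pieri} applies to $\omega=\gamma_j$.

We put $b=p+2\nu\rho_j$ and introduce coordinates $(x,q)$ by
\[
z_i=l_ie^{(\gamma_i,x)}\quad(i\ne j),\qquad z_j=qe^{(\gamma_j,x)} .
\]
Since $\omega_p(k)=\kappa k_j/n_j+(b,\beta_k)+\frac12\beta_k^2$, the function $F=e^{(b,x)}\Psi_p(z)/\Gamma^{(j)}(b)$ satisfies
\[
\Big(\frac\kappa{n_j}q\partial_q+\tfrac12\Delta-\sum_{i\ne j}z_i-\tfrac12b^2\Big)F=qe^{(\gamma_j,x)}F,\qquad F|_{q=0}=\varphi_b .
\]
For generic $b$ this determines the series $F$. Solving it with Lemma \ref{lem:pieri}, we get
\begin{equation}\label{eq:expand}
F=\sum_dq^d\sum_\lambda S_d^{(j)}(\lambda)\,\varphi_{b+\lambda}(x).
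\end{equation}
The inner sums are finite. The $S^{(j)}_d$ are given by \eqref{eq:rec}, with $b$ and $\kappa/n_j$ in place of $a$ and $\kappa$, and with the coefficients $e_\lambda$ attached to $\gamma_j$. Define
\[
Z^{(j)}(b;q)=\sum_dq^d\sum_\lambda S_d^{(j)}(\lambda).
\]
This series is $W_j$-invariant in $b$, because $e_{w\lambda}(wb)=e_\lambda(b)$. By Prop.~\ref{prop:rec}, $Z^{(0)}=Z$.

We now translate Prop.~\ref{prop:layer} into these coordinates. Define $v_j\in\ft_{\mathbb R}$ by $(v_j,\gamma_i)=\log(n_i/l_i)$ for $i\ne j$. Then $x=y+2\rho_j\log\La+v_j$, and $q$ is a positive multiple of $\La^{2h/n_j}$. For $j=0$ we find $q=D\La^{2h}$. Let $x^*(\sigma)$ be the ray on which $z_i=m_i/\sigma^2$ for $i\neq j$, and put $N(\sigma)=\sigma^\varpi e^{4\rho_j^2/\sigma}$.

Fix $\La$, let $s_0\to0$, and put $\sigma=(s_0/\La)e^{\nu s_0/\La}$. The point $(y(s_0),t-s_0/\La)$ has coordinate $x=x^*(\sigma)+o(\sigma)$. At this point \eqref{eq:Phip} gives
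\begin{equation}\label{eq:dict}
\frac{e^{(b,x)}\Psi_p}{N(\sigma)}=(C_j'+o(1))\,e^{(b,v_j)}\La^{b^2/2\nu+2\nu\rho_j^2+\varpi}\,\frac{\Phi_p}{\mathcal N(s_0)},
\end{equation}
where $C_j'>0$ is independent of $b$ and $\La$.

\begin{prop}\label{prop:limit}
There are a sequence $\sigma_n\to0$ and a constant $u\ne0$ such that the functions
\[
F\big(x^*(\sigma_n)+\sigma_n\xi,\,q\big)/N(\sigma_n)
\]
converge locally uniformly in $\xi\in\ft$, $q\in\mathbb C$ and non-resonant $p$, and the limit at $\xi=0$ is $u\,Z^{(j)}(b;q)$.
\end{prop}
\begin{proof}
\emph{Step 1: boundedness.} Define $\Psi^+$ like $\Psi_p$, with $|\omega_p(k)|$ in place of $\omega_p(k)$. It majorizes $\Psi_p$. Since $|\omega_p|\ge\omega_{\Re p}$, the series \eqref{eq:Phip} built from $\Psi^+$ and $\Re p$ is dominated, from any given time on, by a solution of exponent $\Re p$.

By Prop.~\ref{prop:layer}(1) and \eqref{eq:dict}, we have $e^{(\Re b,x)}\Psi^+=O(N(\sigma))$ along a curve $x=x^*(\sigma)+o(\sigma)$, with $q$ as large as we wish. The series $\Psi^+$ increases in each $z_i$, and $N(\sigma-C\sigma^2)=O(N(\sigma))$. So the functions in the statement are locally bounded as $\sigma\to0$. Montel's theorem provides the sequence $\sigma_n$.

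Let $u(b)=\lim\varphi_b(x^*(\sigma_n))/N(\sigma_n)$. In view of \eqref{eq:expand}, we must show that $u$ is a nonzero constant.

\emph{Step 2: $u$ is periodic.} Let $\omega$ be the antidominant short coroot of a simple factor of $\mathsf R_j$. Put $n=\dim Y_\omega$, so that $e^{(\omega,x^*(\sigma))}=O(\sigma^n)$. Choose homogeneous invariants $f_1,\dots,f_k$ of positive degree with $n'=\sum(\deg f_i-1)<n$; the case $k=0$ is allowed. By Lemma \ref{lem:kostant},
\[
[D_{f_1},[\dots,[D_{f_k},e^{(\omega,x)}]\dots]]=e^{(\omega,x)}\mathcal P,
\]
where $\mathcal P$ has weighted degree at most $n'$. Cauchy's estimates in $\xi$ give $\mathcal P\varphi_b=O(\sigma^{-n'}N(\sigma))$ on the ray. We apply both sides to $\varphi_b$, use Lemma \ref{lem:pieri}, divide by $N(\sigma)$ and pass to the limit. For generic $b$ we obtain
\begin{equation}\label{eq:orth}
\sum_{\lambda\in\Sigma}e_\lambda(b)\,u(b+\lambda)\prod_i\big(f_i(b+\lambda)-f_i(b)\big)=0 .
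\end{equation}

By \cite[Thm.~1]{BeF}, the equivariant cohomology of the affine Grassmannian is generated, over that of a point, by classes of complex degree $\deg f-1$ which restrict to $(f(b+\ep_1\lambda)-f(b))/\ep_1$ at $t^\lambda$. This ring surjects onto the equivariant cohomology of $Y_\omega$, a free module of rank $|\Sigma|$ with a single generator in the top degree $n$.

The products in \eqref{eq:orth} therefore span a hyperplane in the space of functions on $\Sigma$. For degree reasons, it is the kernel of the integral over $Y_\omega$, whose coefficients are the $e_\lambda(b)$. So the vector $(e_\lambda(b)u(b+\lambda))_\lambda$ is proportional to $(e_\lambda(b))_\lambda$, and $u(b+\lambda)$ is independent of $\lambda\in W_j\omega$. Doing this for every simple factor, we see that $u$ is periodic under a lattice of full rank in $\ft_{\mathbb R}$.

\emph{Step 3: $u$ is constant.} We imitate the Bohr--Mollerup characterization of the gamma function. The function $\varphi_b$ is holomorphic in $b$ near the real dominant chamber, so by the maximum principle the convergence holds on the whole chamber. There, $\Gamma^{(j)}(b)\varphi_b(x^*(\sigma))$ is a sum of products of an exponential in $b$ and of reciprocals of positive affine functions of $b$. Hence it is log-convex in $b$.

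Unless $u$ vanishes identically, it follows that $\log u+\log\Gamma^{(j)}$ is convex on the chamber. Translate $b$ by periods which go to infinity inside the chamber. The Hessian of $\log\Gamma^{(j)}$ tends to zero, so $\log u$ is convex. Being periodic, it is constant. By analytic continuation $u$ is constant everywhere.

If $u=0$, then the limit at $\xi=0$ vanishes for all $b$ and $q$. This contradicts Prop.~\ref{prop:layer}(2) and \eqref{eq:dict}, because $A(0)\ne0$.
\end{proof}

Combining Props.~\ref{prop:layer}(2) and \ref{prop:limit} with \eqref{eq:dict}, we obtain
\begin{equation}\label{eq:Zj}
Z^{(j)}(b;q)=C_j''\big(A(p)+O(\La^{-1/4})\big)\frac{e^{(b,v_j)}}{\Gamma^{(j)}(b)}\,\La^{b^2/2\nu+2\nu\rho_j^2+\varpi}\,g(\La)\,e^{M_j\La},
\end{equation}
locally uniformly in non-resonant $p$. The constant $C''_j\ne0$ is independent of $p$ and $\La$.

\subsection{Strong coupling}

\begin{thm}\label{thm:strong}
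Let $\ep_1,\ep_2>0$. For admissible $a$, the function $Z(a;q)$ is entire in $q$. There is a constant $\mathsf C_0=\mathsf C_0(G,\ep_1,\ep_2)>0$ such that, for $q=D\La^{2h}$ and $\La\to+\infty$,
\[
Z(a;q)=\mathsf C_0\,P(a)\,q^{\frac{(a,a)}{2\ep_1\ep_2}}\,\La^\delta\exp\Big(\frac{h^2\La^2-h\mu(\ep_1+\ep_2)\La}{\ep_1\ep_2}\Big)\big(1+O(\La^{-1/4})\big),
\]
locally uniformly in admissible $a$.
\end{thm}
\begin{proof}
Take $(\ep_1,\ep_2)=(1,\kappa)$. For $a=p+2\nu\rho_0$ with $p$ non-resonant, define
\[
c(a)=\frac{A(p)\,e^{(a,v_0)}D^{-a^2/2\kappa}}{P(a)\,\Gamma^{(0)}(a)}.
\]
Formula \eqref{eq:Zj} for $j=0$ becomes
\begin{equation}\label{eq:Z0}
\frac{Z(a;q)}{P(a)q^{a^2/2\kappa}}=C_0''\big(c(a)+O(\La^{-1/4})\big)\,\La^{\frac{\dim\mathfrak g}4+\frac{2hE_2}\kappa+\frac{\kappa\rho_0^2}h}\exp\Big(\frac{h^2\La^2-h\mu\La}\kappa+M_0\La\Big).
\end{equation}
In particular $c$ is $W$-invariant. We shall show that it is constant.

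Choose $j\ne0$ with $l_j=1$. The group $W_j$ contains the simple reflection with coroot $\gamma_0$. Put $k=(\gamma_0,b)=\kappa-\theta(a)$. The reflection sends $p$ to $p'=p+k\theta^\vee$, and so it sends $a$ to
\[
a'=a+k\theta^\vee=s_\theta a+\kappa\theta^\vee .
\]
Since $Z^{(j)}$ is invariant and $(v_j,\gamma_0)=0$, formula \eqref{eq:Zj} gives
\[
\frac{A(p')}{\Gamma(1-k)}=\frac{A(p)}{\Gamma(1+k)}.
\]
Next, compare $P(a')$ with $P(s_\theta a)=P(a)$ by means of \eqref{eq:barnes}. The roots with $\alpha(\theta^\vee)=1$ are positive and are permuted by $\alpha\mapsto\theta-\alpha$. Together with their negatives they contribute $\prod\Gamma(1+\alpha(a))/\Gamma(1+\alpha(a'))$. The pair $\pm\theta$ contributes the analogous quotient times $\Gamma(1-k)/\Gamma(1+k)$. Hence
\[
\frac{P(a')\,\Gamma^{(0)}(a')}{P(a)\,\Gamma^{(0)}(a)}=\frac{\Gamma(1-k)}{\Gamma(1+k)}.
\]
Finally, $e^{(a'-a,v_0)}=D^k$ and $(a')^2-a^2=2k\kappa$. These identities give $c(a')=c(a)$. Thus $c$ is invariant under the affine Weyl group $W\ltimes\kappa Q^\vee$.

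For general $\ep_1,\ep_2$, consider $Z(a;q)P(0)/\big(P(a)q^{a^2/2\ep_1\ep_2}\big)$. It is symmetric in $\ep_1,\ep_2$. It is also invariant under a simultaneous rescaling of $a,\ep_1,\ep_2,\La$, by \eqref{eq:barnes} and the identity $\sum_\alpha\alpha(a)^2=2ha^2$. We have shown that its leading coefficient at large $\La$ is periodic under $\ep_2Q^\vee$. By symmetry it is periodic under $\ep_1Q^\vee$ as well.

If $\kappa$ is irrational, these periods generate a dense subgroup of $\ft_{\mathbb R}$, so $c$ is constant. For rational $\kappa$ the same follows from the continuity of $A$ in $\nu$. The constant is nonzero because $A(0)\ne0$.

The same symmetry determines $M_0$ and $E_2$, which do not depend on $\kappa$. To restore $\ep_1$ in \eqref{eq:Z0}, replace $\La$ by $\La/\ep_1$ and $\kappa$ by $\ep_2/\ep_1$. The coefficient of $\La$ in the exponential and the power of $\La$ become
\[
-\frac{h\mu}{\ep_2}+\frac{M_0}{\ep_1}\qquad\text{and}\qquad\frac{\dim\mathfrak g}4+2hE_2\frac{\ep_1}{\ep_2}+\frac{\rho_0^2}h\frac{\ep_2}{\ep_1}.
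\]
Both must be symmetric. So $M_0=-h\mu$ and $2hE_2=\rho_0^2/h$. The latter equals $\dim\mathfrak g/12$ by the formula of Freudenthal and de Vries, and the power is $\delta$.

This proves the theorem off a locally finite union of hyperplanes. Lemma \ref{lem:reg} and the maximum principle in $a$ extend the convergence of the series and the estimate to all admissible points. Finally $\mathsf C_0>0$, because $Z_d(0)>0$ for all $d$.
\end{proof}

\subsection{Large charge}

\begin{thm}\label{thm:main}
Let $G$ be simple and simply connected, and let $\ep_1,\ep_2>0$. With the notation \eqref{eq:const} and \eqref{eq:const2}, there is a constant $\mathsf C=\mathsf C(G,\ep_1,\ep_2)>0$ such that, as $d\to\infty$,
\[
Z_d(a)=\mathsf C\;P(a)\;q_d^{\frac{(a,a)}{2\ep_1\ep_2}-d}\;d^{\frac{\delta-1}2}\;e^{hd-\mathsf B\sqrt d}\,\big(1+O(d^{-1/8})\big),
\]
locally uniformly in admissible $a$.
\end{thm}
\begin{proof}
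As before, we may assume that $\ep_1=1$ and that $p=a-2\nu\rho_0$ is non-resonant. We first bound $Z$ for complex $q$. For $|\phi|\le\pi/h$ put
\[
m(\phi)=\max_{\eta\in\ft_{\mathbb R}}\Re\big(e^{i\phi}V(i\eta)\big).
\]
As $\sum n_k\gamma_k=0$, we have $|\sum n_k\sin(\gamma_k,\eta)|\le C\sum n_k(1-\cos(\gamma_k,\eta))$. Hence $m(\phi)=h\cos\phi$ on some interval $|\phi|\le\phi_0$. The equality $m(\phi)=h$ forces $h\phi\in2\pi\mathbb Z$, so $m(\phi)\le h-c$ for $\phi_0\le|\phi|\le\pi/h$.

Multiply all the $z_k$ in \eqref{eq:Phip} by $e^{i\phi}$. The resulting series solves \eqref{eq:toda} with potential $e^{i\phi}V$. The logarithmic derivative of its norm is at most $m(\phi)\La^2+C$, so its norm at time $t-3/\La$ is at most $\exp(m(\phi)\La^2/2\nu+C\La)$.

Multiplying only $z_0$ by $e^{ih\phi}$ differs from this by an imaginary translation of $y$ in $\Psi_p$, which does not change the moduli $|f_\beta|$. On $[t-3/\La,t]$ these moduli are dominated, up to a bounded factor, by the solution of exponent $\Re p$ having them as initial value. Props.~\ref{prop:layer}(1) and \ref{prop:limit}, with \eqref{eq:dict}, now give
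\begin{equation}\label{eq:crude}
|Z(a;D\La^{2h}e^{ih\phi})|\le\exp\big(h\,m(\phi)\La^2/\kappa+C\La\big).
\end{equation}

Let $1+f(\La)$ be the quotient of $Z(a;D\La^{2h})$ by its main term in Thm.~\ref{thm:strong}. By \eqref{eq:crude}, $f$ has exponential type in the sector $|\arg\La|\le\phi_0/2$, $|\La|\ge1$. On the real axis $f=O(\La^{-1/4})$. Apply the Phragm\'en--Lindel\"of principle to $\La^{1/4}f(\La)e^{\pm iC\La}$, with $C$ large, in the two halves of the sector. We obtain
\begin{equation}\label{eq:PL}
|f(\La)|\le C|\La|^{-1/4}e^{C|\operatorname{Im}\La|}.
\end{equation}

The circle $|q|=q_d$ corresponds to $h|\La|^2=\kappa d$. Cauchy's formula on it reads
\[
Z_d=\frac{h}{2\pi}\,q_d^{-d}\int_{-\pi/h}^{\pi/h}Z(a;q_de^{ih\phi})\,e^{-ihd\phi}\,d\phi .
\]
By \eqref{eq:crude}, the range $|\phi|\ge\phi_0$ contributes $O(e^{(h-c)d})$ to the integral. On the remaining range, the integrand is the main term of Thm.~\ref{thm:strong} at $q_d$, multiplied by
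\[
(1+f)\exp\Big(hd(e^{i\phi}-1-i\phi)-\mathsf B\sqrt d\,(e^{i\phi/2}-1)+O(\phi)\Big).
\]
Put $\phi=w/\sqrt d$. The exponential is bounded by $Ce^{-cw^2}$, and its exponent is
\[
-\tfrac12hw^2-\tfrac i2\mathsf Bw+O\big(d^{-1/2}(1+|w|^3)\big).
\]
By \eqref{eq:PL}, $|f|\le Cd^{-1/8}e^{C|w|}$. The integral of this factor over $\phi$ is therefore
\[
\sqrt{\frac{2\pi}{hd}}\;e^{-\mathsf B^2/8h}\big(1+O(d^{-1/8})\big).
\]
The main term at $q_d$ is a positive constant times $P(a)q_d^{a^2/2\kappa}d^{\delta/2}e^{hd-\mathsf B\sqrt d}$, and the theorem follows.
\end{proof}

\begin{cor}
For admissible $a$, the entire function $Z(a;\cdot)$ has order exactly $1/h$ and type $h^2D^{-1/h}/\ep_1\ep_2$. Moreover
\[
\prod_{\alpha\in\mathsf R}\frac{\Gamma_2(\ep_1+\ep_2+\alpha(a))}{\Gamma_2(\ep_1+\ep_2)}=\lim_{d\to\infty}q_d^{-\frac{(a,a)}{2\ep_1\ep_2}}\frac{Z_d(a)}{Z_d(0)} .
\]
\end{cor}

\begin{example}
For $G=Sp_{2r}$ all the $n_i$ equal $1$, and $\Omega^2$ is twice the Cartan matrix of type $A_r$. Thus
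\[
h=r+1,\qquad D=2^{1-r},\qquad\mu=\sqrt2\Big(\cot\frac\pi{4r+4}-1\Big).
\]
The moduli space of framed symplectic sheaves of \cite{Sc} is irreducible, and proper and birational over $\cU^d$. So Thm.~\ref{thm:main} gives the asymptotics of its equivariant volume too.
\end{example}

\begin{example}
Take $G=SL_2$, $a=0$ and $\ep_1=\ep_2=1$. By Stirling's formula, the theorem becomes
\[
Z_d\sim\mathrm{const}\cdot\frac{4^d\,d^{9/8}\,e^{-4\sqrt{2d}}}{d!^2}.
\]
The first three volumes are $1/2$, $11/108$ and $61/5184$, with successive ratios $0.2037$ and $0.1155$. The right-hand side gives the ratios $0.2094$ and $0.1162$.
\end{example}

\end{document}
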